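\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
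\newcommand{\e}{\epsilon}
\newcommand{\ov}{\overline}

\title{A Stallings theorem for discrete quantum groups and tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to Morita equivalence, a finitely generated rigid C*-tensor category has more than one end if and only if it is a non-trivial amalgamated free product or an HNN extension over a fusion category. This extends Stallings' theorem to discrete quantum groups and to standard invariants of subfactors. For a discrete quantum group, the condition is that the first cohomology with coefficients in the group algebra does not vanish. Among finitely generated torsion-free discrete quantum groups, it characterizes the free products and the duals of free complexifications, and we deduce that those of cohomological dimension one are classical free groups.
\end{abstract}

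\maketitle

\section{Introduction}

Free products of groups are easy to build and much harder to recognize. Kurosh's theorem decomposes a group which is already known to lie inside a free product. Stallings' theorem \cite{St68,St71} needs no such information: a finitely generated group splits over a finite subgroup, as an amalgamated free product or as an HNN extension, exactly when its Cayley graph has more than one end. The number of ends can be read from $H^{1}(\Gamma,\C[\Gamma])$, and this led Stallings to the proof that finitely generated groups of cohomological dimension one are free.

For discrete quantum groups, the constructive side of this theory is well developed. There are amalgamated free products \cite{Wa,Ve}, HNN extensions \cite{Fi}, fundamental quantum groups of graphs \cite{FF}, and operations with no classical counterpart such as the free complexification \cite{Ba08}. Freslon and Weber \cite{FW} obtained a result of Kurosh type by classifying the quantum subgroups of $\widehat{U}_{N}^{+}$, and Hoshino and Kitamura \cite{HK} extended the classification to free products of such quantum groups. In \cite{FW} the subgroups turn out to be built from free products, free wreath products and free complexifications. The authors find this surprising, and they point out that there is no precise notion of freeness for a quantum group. All these results start from a quantum group with a given free structure. To our knowledge, no geometric or cohomological condition was known to force such a structure on an arbitrary quantum group.

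We show here that Stallings' condition does. The result is best stated for a finitely generated rigid C*-tensor category, whose fusion graph replaces the Cayley graph. If this graph has more than one end, then the category is Morita equivalent to an amalgamated free product or an HNN extension over a fusion category, and the converse holds up to Morita equivalence. This applies to every subfactor whose principal graph has more than one end. For a discrete quantum group $\widehat{\G}$, unimodular or not, a splitting exists if and only if $\Ext^{1}_{\OO(\G)}(\C,\OO(\G))\neq 0$. The statement differs from the classical one in two ways: Morita equivalence cannot be avoided, and the stable letter of an HNN extension need not be invertible. The second point accounts for the role of free complexifications, which are precisely the HNN extensions over the trivial subcategory.

The classical proofs take a cut of minimal size in the Cayley graph and compare it with its intersections with its translates. A tensor category does not act on its fusion graph, and the analogue of such an intersection is a family of non-central projections rather than a set of vertices. Our main task is to show that these quantum cuts are never smaller than the ordinary cuts of Morita equivalent categories. We measure them by von Neumann dimension, which gives a submodular function, and we prove that its smallest minimizers assemble into an intermediate subfactor. This subfactor produces the required ordinary cut. The step is inspired by Hamidoune's method of atoms \cite{Ha} and its linear version \cite{BSZ}. Once it is established, we can adapt the minimality argument of Stallings, the lexicographic ordering of Bergman \cite{Be} and the construction of a tree by Dunwoody \cite{Du}.

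The paper is organized as follows. Section \ref{sec:prelim} fixes the notation and defines splittings. Section \ref{sec:cuts} studies ordinary cuts and shows that cuts of minimal size exist. Quantum cuts are treated in Section \ref{sec:quantum}, where we obtain a cut which is nested with all its translates, see Theorem \ref{thm:nested}. Section \ref{sec:splitting} turns this cut into a splitting and contains our main result, Theorem \ref{thm:main}. Section \ref{sec:applications} is devoted to quantum groups. It gives the cohomological criterion in Theorem \ref{thm:cohomology}, the torsion-free case in Theorem \ref{thm:torsionfree} and the characterization of free groups in Theorem \ref{thm:cd}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tensor categories and their ends}

By a \emph{tensor category} we mean a rigid C*-tensor category with simple unit $\one$, closed under finite direct sums and subobjects; see \cite{NT}. It is a \emph{fusion category} if the set $\Irr$ of classes of simple objects is finite. Tensor subcategories are full and closed under conjugates, sums and subobjects, and we identify them with their sets of simple objects. We write $ab$ for $a\otimes b$, $d$ for the dimension and $\Tr$ for the categorical trace. If $S$ and $S'$ are sets of simple objects, $SS'$ is the set of simple summands of the objects $ab$ with $a\in S$ and $b\in S'$.

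Throughout, $\CC$ is a finitely generated tensor category and $X\cong\ov{X}$ is a generating object containing $\one$. The \emph{fusion graph} has vertex set $\Irr(\CC)$, with an edge between $a$ and $a'$ when $a'\subset aX$. A connected locally finite graph has \emph{more than one end} if its vertices can be divided into two infinite sets joined by finitely many edges. This property is invariant under quasi-isometry, so for the fusion graph it does not depend on $X$.

A compact quantum group $\G$ has a Hopf $*$-algebra $\OO(\G)$ and a tensor category $\Rep(\G)$. Its discrete dual $\widehat{\G}$ is \emph{finitely generated} if $\Rep(\G)$ is. The quantum subgroups of $\widehat{\G}$ correspond to the Hopf $*$-subalgebras of $\OO(\G)$, or equivalently to the tensor subcategories of $\Rep(\G)$.

\subsection{Morita equivalence}

By Popa's theorem \cite{Po}, see also \cite{BHP}, we may realize $\CC$ as a full category of bimodules over a II$_{1}$ factor $N$, in such a way that the left and right dimensions of every object are equal to $d$. This gives a concrete description of the Morita class of $\CC$.

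\begin{de}
A \emph{site} $i$ consists of a II$_{1}$ factor $N_{i}$ and an irreducible $N_{i}$-$N$-bimodule $a_{i}$, with equal and finite left and right dimensions, such that $\ov{a}_{i}a_{i}\in\CC$. For two sites $i$ and $j$, we denote by $\CC_{ij}$ the category of subbimodules of the bimodules $a_{i}x\ov{a}_{j}$ with $x\in\CC$. The site $(N,L^{2}(N))$ is denoted by $o$, and we set $I_{i}=\Irr(\CC_{io})$.
\end{de}

Dimensions are multiplicative, so each non-zero object of $\CC_{ij}$ has equal left and right dimensions $d\geqslant 1$. The tensor categories \emph{Morita equivalent} to $\CC$ are the categories $\CC_{ii}$. We will use the following facts from subfactor theory, of which the first three are standard.

\begin{enumerate}[(F1)]
\item For $a,y\in I_{i}$, let $L(a,y)$ be the space of bounded left $N_{i}$-linear maps from $a$ to $y$, written on the right. It is the space of bounded vectors of $\ov{a}y$, and the evaluation map $\ov{a}b\ov{b}y\to\ov{a}y$ is given by composition. The inclusion $N\subset L(a,a)$ is irreducible and has finite index.
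\item Taking commutants on $a\in I_{i}$ exchanges the intermediate subfactors $N\subset R\subset L(a,a)$ and $N_{i}\subset\widetilde{N}\subset\End(a_{N})$. Let $a'$ denote $a$ seen as an $\widetilde{N}$-$N$-bimodule. After an amplification of $\widetilde{N}$, which we leave implicit, it defines a site $k$. We have $\ov{a'}a'=L^{2}(R)$ and $a=ma'$, where $m=L^{2}(\widetilde{N})$ is a simple object of $\CC_{ik}$.
\item Let $U\neq 0$ be a right module and $K$ a left module over a II$_{1}$ factor $M$. Then $K_{0}\mapsto UK_{0}$ is a lattice isomorphism from the closed submodules of $K$ onto the closed $\End(U_{M})$-invariant subspaces of $UK=U\otimes_{M}K$.
\item An object $P\in\CC$ containing $\one$ once carries only finitely many Q-system structures up to isomorphism \cite{IK}. In other words, there are finitely many extensions $N\subset R$ with $L^{2}(R)\cong P$, up to isomorphisms fixing $N$.
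\end{enumerate}

\subsection{Splittings}

One definition covers both amalgamated free products and HNN extensions. The symbols $\e,\delta,\eta,\zeta$ will always denote signs.

\begin{de}\label{de:splitting}
Let $\FF$ be a tensor subcategory of a tensor category $\DD$. Consider four sets $H_{\e\delta}\subset\Irr(\DD)$ which together generate $\DD$ and satisfy
\begin{equation}\label{eq:context}
H_{\e\delta}H_{\delta\eta}\subset H_{\e\eta},\qquad \ov{H_{\e\delta}}=H_{\delta\e},\qquad \FF\subset H_{\e\e}.
\end{equation}
The \emph{letters} are the elements of $H_{\e\e}^{\circ}=H_{\e\e}\setminus\FF$ and of $H^{\circ}_{\e,-\e}=H_{\e,-\e}$. A \emph{reduced word from $\e_{0}$ to $\e_{n}$} is a product $g_{1}\cdots g_{n}$ with $n\geqslant1$ and $g_{t}\in H^{\circ}_{\e_{t-1},-\e_{t}}$. The family $H$ is a \emph{splitting of $\DD$ over $\FF$} if no reduced word contains $\one$.

If $H_{+-}=\emptyset$, we call $\DD$ the \emph{amalgamated free product} of $H_{++}$ and $H_{--}$ over $\FF$. Otherwise we call it an \emph{HNN extension} of $H_{++}$ over $\FF$. The splitting is \emph{non-trivial} if $H_{+-}\neq\emptyset$ or if $H_{++}\neq\FF\neq H_{--}$.
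\end{de}

The conjugate of a reduced word from $\e$ to $\delta$ is a reduced word from $-\delta$ to $-\e$. When $H_{+-}=\emptyset$, the reduced words are the alternating ones and the condition is freeness with amalgamation. For $\DD=\Rep(\G)$, it says that the natural map from the amalgamated free product of Hopf algebras \cite{Wa} onto $\OO(\G)$ preserves the Haar states, which means that it is an isomorphism. When $H_{+-}$ contains an invertible object $t$, we have $H_{+-}=H_{++}t$ and $H_{--}=t^{-1}H_{++}t$, and the condition is Britton's lemma.

\begin{ex}\label{ex:complexification}
Let $v$ be a generating representation of a compact quantum group $\mathbb{H}$ and let $z$ be the identity character of the circle $\mathbb{T}$. The \emph{free complexification} of $(\mathbb{H},v)$ is given by the subalgebra of $\OO(\mathbb{H})\ast\OO(\mathbb{T})$ generated by the coefficients of $vz$ \cite{Ba08}. It is an HNN extension over the trivial category. Indeed, let $H_{++}$, $H_{+-}$ and $H_{--}$ consist of the simple summands of the objects $(v\ov{v})^{n}$, $(v\ov{v})^{n}vz$ and $\ov{z}(\ov{v}v)^{n}z$ respectively. In a reduced word no occurrence of $z$ cancels, so it does not contain $\one$. By \cite{Ba97}, this covers $U_{N}^{+}$.
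\end{ex}

\section{Cuts in fusion graphs}\label{sec:cuts}

\subsection{Weights and coverings}

Let $i$ be a site. For $a,a'\in I_{i}$ and $b\in\CC$, set
\[
\nu(a)=d(a)^{2},\qquad w_{b}(a,a')=d(a)d(a')\dim\Mor(a',ab),
\]
and extend both functions to subsets by summation. We have $w_{b}(a,a')=w_{\ov{b}}(a',a)$ and $w_{b}(a,I_{i})=d(b)\nu(a)$. The weights $w_{X}$ make $I_{i}$ a connected locally finite graph in which every edge has weight at least $1$.

\begin{de}
For $A\subset I_{i}$ and $n\geqslant1$, set $c_{n}(A)=w_{X^{n}}(A,A^{c})$. The \emph{cost} of $A$ is $c(A)=c_{1}(A)$. We call $A$ a \emph{cut} if $c(A)<\infty$ and both $A^{+}=A$ and $A^{-}=A^{c}$ are infinite. A \emph{marked cut} is a pair $(A,a)$ where $A$ is a cut and $a\in A$ has a neighbour outside $A$.
\end{de}

By local finiteness, all the numbers $c_{n}(A)$ are finite when $A$ is a cut.

\begin{lem}\label{lem:ends}
The graph $I_{i}$ has a cut if and only if the fusion graph of $\CC_{ii}$ has more than one end.
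\end{lem}

\begin{proof}
The object $Y=a_{i}X\ov{a}_{i}$ generates $\CC_{ii}$. Say that $g\in\Irr(\CC_{ii})$ and $y\in I_{i}$ are related if $y\subset ga_{i}$. Each vertex of either graph is related to a vertex of the other. If $(g,y)$ and $(g',y')$ are related pairs, then $y'\subset yX$ implies $g'\subset gY$, and $g'\subset gY$ implies $y'\subset y\ov{a}_{i}Ya_{i}$. The two graphs are therefore quasi-isometric.
\end{proof}

We now replace translation by a simple object $g\in\CC_{ji}$ with a weighted graph covering both $I_{j}$ and $I_{i}$. For each $a\in I_{i}$, choose a partition of unity of $\End(ga)$ into non-zero projections, each with isotypic range. Let $\Xi$ be the set of all these projections. If $\xi\in\End(ga)$ has range a multiple of $y\in I_{j}$, set $p(\xi)=y$ and $q(\xi)=a$. For $x\in\CC_{io}$, let
\[
\xi_{x}=\sum_{\phi}(1\otimes\phi)\xi(1\otimes\phi^{*})\in\End(gx),
\]
where $\phi$ runs over a maximal family of isometries $q(\xi)\to x$ with orthogonal ranges. For $a=q(\xi)$ and $b\in\CC$, define
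\[
\nu(\xi)=\frac{d(a)}{d(g)}\Tr(\xi),\qquad w_{b}(\xi,\xi')=\frac{d(a)}{d(g)}\Tr\big((\xi\otimes1_{b})\,\xi'_{ab}\big).
\]
These weights are additive in $b$, and they are non-negative because they are traces of products of two projections. We define $c_{n}$ and $c$ on subsets of $\Xi$ as before. When the chosen projections are the isotypic ones, we write $\Xi_{g}$ for $\Xi$.

\begin{lem}\label{lem:covering}
Let $\xi,\xi'\in\Xi$ and let $\pi$ be one of the maps $p$ and $q$.
\begin{enumerate}
\item We have $w_{b}(\xi,\xi')=w_{\ov{b}}(\xi',\xi)$.
\item There is a simple object $b$ with $w_{b}(\xi,\xi')>0$.
\item The map $\pi$ has finite fibres, and for every vertex $y$ of its target,
\[
\nu(\pi^{-1}(y))=\nu(y),\qquad \frac{w_{b}(\xi,\pi^{-1}(y))}{\nu(\xi)}=\frac{w_{b}(\pi(\xi),y)}{\nu(\pi(\xi))}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Set $a=q(\xi)$ and $a'=q(\xi')$.

(1) Let $\psi:a\to a'\ov{b}$ be the Frobenius transform of $\phi^{*}:ab\to a'$. Then
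\[
\Tr\big((\xi\otimes1)(1\otimes\phi)\xi'(1\otimes\phi^{*})\big)=\Tr\big((\xi'\otimes1)(1\otimes\psi)\xi(1\otimes\psi^{*})\big).
\]
As $\phi$ runs over a maximal family of isometries with orthogonal ranges, so does $(d(a)/d(a'))^{1/2}\psi$. Summing gives the result.

(2) Take $b=\ov{a}a'$ and let $\phi:a'\to a\ov{a}a'$ be the isometry given by $\one\subset a\ov{a}$. The compression of $\xi\otimes1_{b}$ by $1\otimes\phi$ is a positive multiple of the partial trace of $\xi$ over $a$, which is a positive scalar since $g$ is simple. Hence $w_{b}(\xi,\xi')>0$, and we can pass to a simple summand of $b$.

(3) The statements on fibres follow from $d(ga)=d(g)d(a)$, $d(\ov{g}y)=d(g)d(y)$ and Frobenius reciprocity. The sum of the $\xi'_{ab}$ over $q^{-1}(y)$ is $1_{g}\otimes z$, where $z$ is the $y$-isotypic projection of $ab$. The partial trace of $z$ over $b$ is the scalar $w_{b}(a,y)/\nu(a)$, which gives the formula for $q$. The sum of the $\xi'_{ab}$ over $p^{-1}(y)$ is the $y$-isotypic projection of $gab$. Since the range of $\xi$ is a multiple of $p(\xi)$, the trace of its product with $\xi\otimes1_{b}$ is $\Tr(\xi)w_{b}(p(\xi),y)/\nu(p(\xi))$.
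\end{proof}

In particular, $\Xi$ is locally finite, edges can be projected and lifted along $\pi$, and $c_{n}(\pi^{-1}(A))=c_{n}(A)$. A co-area argument lets us go back from $\Xi$ to the target of $\pi$. We call two sets \emph{almost equal} if their symmetric difference is finite.

\begin{lem}\label{lem:coarea}
Let $A$ be a cut and let $T\subset\Xi$ be almost equal to $\pi^{-1}(A)$. There are cuts $A_{1},\dots,A_{r}$ almost equal to $A$ and numbers $\theta_{l}>0$ with sum $1$ such that
\[
\sum_{l}\theta_{l}\,c_{n}(A_{l})\leqslant c_{n}(T)\quad\text{for all } n.
\]
If equality holds for $n=1$ and $\xi\in T$ has a neighbour outside $T$, then $(A_{l},\pi(\xi))$ is a marked cut for some $l$.
\end{lem}

\begin{proof}
The function $F(y)=\nu(T\cap\pi^{-1}(y))/\nu(y)$ takes values in $[0,1]$ and equals $1_{A}$ outside a finite set. Let the $A_{l}$ be the distinct sets $\{F>t\}$ for $0<t<1$, and let $\theta_{l}$ be the length of the corresponding interval of values of $t$. By Lemma \ref{lem:covering},
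\[
w_{b}(y,y')\big(F(y)-F(y')\big)=\sum_{\pi(\xi)=y,\ \pi(\xi')=y'}w_{b}(\xi,\xi')\big(1_{T}(\xi)-1_{T}(\xi')\big).
\]
Taking positive parts and summing over $y$ and $y'$ gives the inequality. In the case of equality, an edge from $\xi\in T$ to $\xi'\notin T$ forces $F(\pi(\xi))>F(\pi(\xi'))$, and we choose $t$ between these values.
\end{proof}

To compare cuts at different sites, we attach to $A\subset I_{i}$ and $a\in I_{i}$ the \emph{profile}
\[
\rho_{A,a}(b)=w_{b}(a,A)/\nu(a),\qquad b\in\CC.
\]
We write $\rho'\prec\rho$ if $\rho'(b)\leqslant\rho(b)$ for all but finitely many simple $b$, with strict inequality for infinitely many. This is a strict partial order.

\begin{lem}\label{lem:profile}
Let $\{\pi,\pi'\}=\{p,q\}$ and consider subsets $T=\pi^{-1}(A)$ and $T'=\pi'^{-1}(A')$ of $\Xi$. For $\xi\in\Xi$, set $\rho=\rho_{A,\pi(\xi)}$ and $\rho'=\rho_{A',\pi'(\xi)}$.
\begin{enumerate}
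\item If $T'\subsetneq T$, then $\rho'\leqslant\rho$ and $\rho'\neq\rho$.
\item If $T'\setminus T$ is finite and $T\setminus T'$ is infinite, then $\rho'\prec\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:covering}, $\nu(\xi)(\rho(b)-\rho'(b))=w_{b}(\xi,T\setminus T')-w_{b}(\xi,T'\setminus T)$. For each $\xi'$, the set of simple $b$ with $w_{b}(\xi,\xi')>0$ is finite and non-empty. For each $b$, there are finitely many such $\xi'$. Both statements follow.
\end{proof}

\subsection{Narrow cuts}

Until the end of Section \ref{sec:quantum}, we assume that some site has a cut. Let $\kappa$ be the infimum of the costs of all cuts at all sites, and call a cut \emph{narrow} if its cost is $\kappa$. Costs are not integers, so the existence of narrow cuts requires a proof.

\begin{prop}\label{prop:narrow}
Narrow cuts exist. As $(A,a)$ runs over the marked narrow cuts at all sites, the profile $\rho_{A,a}$ and the sequence $(c_{n}(A))_{n}$ take only finitely many values.
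\end{prop}

\begin{proof}
Write $\partial A$ for the set of edges between $A$ and $A^{c}$. Call a cut $A$ \emph{reduced} if there is no non-empty finite set $T$ with $\partial T\subset\partial A$. If there is such a set, then $A\triangle T$ is a cut with boundary $\partial A\setminus\partial T$. Thus $\kappa$ is the infimum of the costs of reduced cuts, and narrow cuts are reduced.

Let $(A_{n},a_{n})$ be a sequence of reduced marked cuts of bounded cost. We will pass to subsequences freely. Since $d(a_{n})\leqslant c(A_{n})$, the objects $\ov{a}_{n}a_{n}\in\CC$ have bounded dimension. We may therefore write $\ov{a}_{n}a_{n}=P\oplus Z_{n}$, where $P$ is fixed and each simple object occurs in only finitely many $Z_{n}$. For large $n$, the object $Z_{n}$ has no summand in common with $\one$, $P$, $\ov{P}$ or $PP$, so $P$ defines an intermediate subfactor of $N\subset L(a_{n},a_{n})$. By (F4) we may assume that these extensions of $N$ are all isomorphic. Then (F2) gives a fixed site $k$, a fixed $y\in I_{k}$ with $\ov{y}y=P$, and simple objects $m_{n}$ with $a_{n}=m_{n}y$.

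For fixed $L$ and large $n$,
\[
\dim\End(yX^{L})=\dim\Mor(X^{2L},P)=\dim\Mor(X^{2L},\ov{a}_{n}a_{n})=\dim\End(a_{n}X^{L}).
\]
Tensoring with $m_{n}$ is then fully faithful on the subobjects of $yX^{L}$. It therefore identifies balls around $y$, of radii tending to infinity, with the balls of the same radii around $a_{n}$, and it multiplies the weights by $d(m_{n})^{2}$. We may assume that the preimages of the sets $A_{n}$ converge pointwise to a set $A\subset I_{k}$. Any finite subset of $\partial A$ is mapped into $\partial A_{n}$ for large $n$. Hence $\partial A$ is finite and
\begin{equation}\label{eq:limit}
d(m_{n})^{2}c(A)\leqslant c(A_{n})\quad\text{for large } n.
\end{equation}
The set $A$ contains $y$ but not all its neighbours. If $A$ or $A^{c}$ were finite, its image would contradict the fact that $A_{n}$ is reduced. So $(A,y)$ is a marked cut.

Applied to a minimizing sequence, this produces a narrow cut. If all the $A_{n}$ are narrow, then \eqref{eq:limit} is an equality and $d(m_{n})=1$. Tensoring with the invertible object $m_{n}$ is then an isomorphism for all the weights $w_{b}$. It maps $\partial A$ onto $\partial A_{n}$, hence $(A,y)$ onto $(A_{n},a_{n})$. Every sequence of marked narrow cuts thus has a subsequence on which both invariants are constant.
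\end{proof}

\section{Quantum cuts}\label{sec:quantum}

\subsection{Fields of submodules}

In this section, modules are Hilbert modules of finite dimension, submodules are closed, and $d$ denotes the right dimension. It will be important to allow modules with no left action.

\begin{de}
Let $g$ be a right $N_{i}$-module. A \emph{field} over $g$ is a family $V$ of right $N$-submodules $V_{a}\subset ga$, indexed by $a\in I_{i}$. For $x\in\CC_{io}$, let $V_{x}\subset gx$ be the sum of the spaces $(1\otimes\phi)V_{a}$ with $a\in I_{i}$ and $\phi\in\Mor(a,x)$. The field is \emph{flat at $a$} if $V_{a}X=V_{aX}$. Its \emph{cost} is
\[
c(V)=\frac12\sum_{a\in I_{i}}d(a)\dist(V_{a}X,V_{aX}),\qquad\text{where }\dist(K,L)=d(K\vee L)-d(K\wedge L).
\]
The field is \emph{equivariant} if $g\in\CC_{ji}$ for some site $j$ and each $V_{a}$ is a subbimodule.
\end{de}

For any function $\Phi$ of fields, we write $\widehat{\Phi}(V)=\Phi(V)/d(g)$. Fields over $g$ form a complete lattice, and the maps $V\mapsto V_{a}X$ and $V\mapsto V_{aX}$ preserve meets, joins and orthogonal complements. We have
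\begin{equation}\label{eq:submodular}
c(V^{\perp})=c(V),\qquad c(V\wedge V')+c(V\vee V')\leqslant c(V)+c(V').
\end{equation}
The inequality follows from the formula $\dist(K,L)=2d(K\vee L)-d(K)-d(L)$, the modularity of $d$ and the inclusion $(K\wedge K')\vee(L\wedge L')\subset(K\vee L)\wedge(K'\vee L')$.

Let $V$ be an equivariant field over a simple object $g$. Each non-zero term of $c(V)$ is at least $1/2$, so $c(V)<\infty$ implies that $V$ is flat outside a finite set. Splitting each isotypic projection along $V_{a}\oplus V_{a}^{\perp}$ defines a covering $\Xi(V)$. Let $T(V)\subset\Xi(V)$ be the set of projections lying under $V$. If $e_{a}$ and $f_{a}$ denote the projections onto $V_{a}X$ and $V_{aX}$, the symmetry of $w_{X}$ gives
\begin{equation}\label{eq:rank}
c(T(V))=\frac{1}{2d(g)}\sum_{a}d(a)\Tr\big((e_{a}-f_{a})^{2}\big)\leqslant\widehat{c}(V).
\end{equation}
The inequality holds because $e_{a}-f_{a}$ is a contraction supported on $e_{a}\vee f_{a}-e_{a}\wedge f_{a}$. It is an equality if $e_{a}$ and $f_{a}$ commute for all $a$.

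\subsection{From quantum cuts to cuts}

Fix a cut $A\subset I_{i}$. Fix also a finite set $B\subset A$ which contains all the vertices of $A$ having a neighbour outside $A$, and such that every connected component of $\Omega=A\setminus B$ is infinite. Any finite subset of $A$ is contained in such a set $B$. There are finitely many components, and we choose one vertex in each, say $b_{1},\dots,b_{h}$.

A field is \emph{admissible} if it vanishes outside $A$ and is flat on $\Omega$. If an admissible field vanishes at a vertex of $\Omega$, flatness makes it vanish on the whole component. A \emph{quantum cut} is an admissible equivariant field over a simple object which does not vanish identically on $\Omega$. The following result is the central step of the paper.

\begin{prop}\label{prop:key}
Let $\Phi(V)=c(V)+\sum_{y}t_{y}d(V_{y})$, where $(t_{y})$ is a finitely supported family of real numbers. There are a site $k$, a simple object $m\in\CC_{ik}$, a quantum cut $W$ over $\ov{m}$ and a non-empty union $\Omega'$ of components of $\Omega$ such that:
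\begin{enumerate}
\item $mW_{b}\cong b$ for $b\in\Omega'$, and $W_{b}=0$ for $b\in\Omega\setminus\Omega'$;
\item $\widehat{\Phi}(W)\leqslant\widehat{\Phi}(V)$ for every quantum cut $V$;
\item $\widehat{c}(W)$ belongs to a finite set which does not depend on $(t_{y})$.
\end{enumerate}
\end{prop}

\begin{proof}
For $a\in\Omega$, let $\lambda(a)$ be the minimum of $\widehat{\Phi}(V)$ over the quantum cuts $V$ over $\ov{a}$ such that $V_{a}\subset\ov{a}a$ contains $\one$. Such fields exist: take $V_{y}=\ov{a}y$ for $y\in A$. The minimum exists because $c$ and $\Phi$ take finitely many values on quantum cuts over a given object. Indeed, they are fixed finite linear combinations of dimensions of subbimodules of fixed bimodules.

\emph{Step 1: a canonical minimizer.} Let $U\neq0$ be a right $N$-module. Let $\mathcal{L}_{U}$ be the set of pairs $(r,V)$, where $r$ is a right $N_{i}$-submodule of $U\ov{a}$ and $V$ is a field over $U\ov{a}$ such that
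\begin{itemize}
\item $V$ is flat on $\Omega$;
\item $V_{y}\supset ry$ for all $y$, with equality for $y\notin A$;
\item $V_{a}$ contains $U=U\one\subset U\ov{a}a$.
\end{itemize}
The set $\mathcal{L}_{U}$ is closed under meets and joins of non-empty families. For such a pair, $V/r$ is an admissible field over $U\ov{a}/r$ and $c(V/r)=c(V)$. Set
\[
\Psi(r,V)=\Phi(V/r)+\lambda(a)d(r).
\]
This function is bounded and continuous along monotone nets. It differs from $c(V)$ by a linear combination of dimensions, so it is submodular by \eqref{eq:submodular}.

Let $\mu=\inf\Psi$. Submodularity gives $\Psi(x\wedge x')-\mu\leqslant(\Psi(x)-\mu)+(\Psi(x')-\mu)$. If $\Psi(x_{n})\leqslant\mu+2^{-n}$, it follows that $\bigvee_{n}\bigwedge_{l\geqslant n}x_{l}$ is a minimizer. It also follows that the meet of all minimizers is a minimizer. This smallest minimizer is invariant under the unitary group of $\End(U_{N})$. By (F3), it has the form $(Ur_{0},UV_{0})$ for a pair $(r_{0},V_{0})\in\mathcal{L}_{\one}$ consisting of subbimodules.

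For every pair of this kind, $\Psi(Ur_{0},UV_{0})=d(U)\Psi(r_{0},V_{0})$. Since $\ov{a}$ is simple, either $r_{0}=\ov{a}$ or $r_{0}=0$. In the first case $\Psi(r_{0},V_{0})=\lambda(a)d(a)$, and in the second case the least possible value is also $\lambda(a)d(a)$. Therefore
\begin{equation}\label{eq:mu}
\mu=\lambda(a)d(U)d(a),
\end{equation}
and the smallest minimizer is $(0,UV^{a})$, where $V^{a}$ is the smallest field attaining the minimum which defines $\lambda(a)$. In particular, $V^{a}$ does not depend on $U$.

\emph{Step 2: comparison with a quantum cut.} Let $V$ be a quantum cut over $g$, and let $a\in\Omega$ be such that $U=V_{a}\neq0$. The Frobenius transform $\varphi:U\ov{a}\to g$ of the inclusion $U\subset ga$ is onto, since $g$ is simple. The pair formed by $\ker\varphi$ and the preimage of $V$ lies in $\mathcal{L}_{U}$, and the value of $\Psi$ on it is $\Phi(V)+\lambda(a)(d(U)d(a)-d(g))$. By \eqref{eq:mu},
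\begin{equation}\label{eq:lambda}
\widehat{\Phi}(V)\geqslant\lambda(a).
\end{equation}
If equality holds, this pair contains the smallest minimizer, so that
\begin{equation}\label{eq:transitive}
(\varphi\otimes1)(V_{a}V^{a}_{y})\subset V_{y}\quad\text{for all } y\in I_{i}.
\end{equation}

For $a\in\Omega$, the set $S(a)=\{b\in\Omega\mid V^{a}_{b}\neq0\}$ is a union of components and contains $a$. Applying \eqref{eq:lambda} to $V^{a}$ gives $\lambda(b)\leqslant\lambda(a)$ for $b\in S(a)$. Thus $\lambda$ is constant on components. Let $\lambda_{0}$ be its minimum and let $\Omega_{0}$ be the set where it is attained. Then $S(a)\subset\Omega_{0}$ for $a\in\Omega_{0}$, and $\widehat{\Phi}(V)\geqslant\lambda_{0}$ for every quantum cut $V$.

\emph{Step 3: stability under adjoints.} Let $R(a,y)\subset L(a,y)$ be the space of bounded vectors of $V^{a}_{y}\subset\ov{a}y$, and set $\sigma(a,y)=d(V^{a}_{y})/(d(a)d(y))$. Let $a\in\Omega_{0}$, $b\in S(a)$ and $y\in I_{i}$, and let $x\in R(a,b)$ be non-zero. We regard $x$ as an operator from $\ov{b}y$ to $\ov{a}y$ by left multiplication. By \eqref{eq:transitive} for the field $V^{a}$ at the vertex $b$, it maps $V^{b}_{y}$ into $V^{a}_{y}$. That is, $xe_{b}=e_{a}xe_{b}$, where $e_{a}$ and $e_{b}$ are the projections onto these subspaces.

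Let $\Tr$ be the canonical trace on the right $N$-linear operators on $\ov{a}y\oplus\ov{b}y$. The functional $z\mapsto\Tr(e_{a}z)$ on $L(a,a)$ is normal and $N$-central. Since $N\subset L(a,a)$ is irreducible, it is a multiple of the trace, namely $\sigma(a,y)\Tr$. The same holds for $b$. Therefore
\begin{equation}\label{eq:trace}
\Vert e_{a}x(1-e_{b})\Vert_{2}^{2}=\Tr(e_{a}xx^{*})-\Tr(e_{b}x^{*}x)=\big(\sigma(a,y)-\sigma(b,y)\big)\Tr(x^{*}x).
\end{equation}
Hence $\sigma(b,y)\leqslant\sigma(a,y)$ for all $y$, and in particular $S(b)\subset S(a)$.

Let $\Omega'$ be minimal among the sets $S(a)$ with $a\in\Omega_{0}$. Then $S(a)=\Omega'$ for all $a\in\Omega'$, so $\sigma(a,y)=\sigma(b,y)$ for all $a,b\in\Omega'$. Now \eqref{eq:trace} gives $e_{a}x=xe_{b}$, so $x^{*}$ maps $V^{a}_{y}$ into $V^{b}_{y}$. Taking $y=a$ and applying $x^{*}$ to $1\in R(a,a)$, we get $x^{*}\in R(b,a)$.

\emph{Step 4: the new site.} For $a,b\in\Omega'$, the spaces $R(a,b)$ are non-zero and ultraweakly closed. They are stable under composition and adjoints, and $R(a,a)\supset N$. The bounded matrices with entries in these spaces form a von Neumann algebra on $\bigoplus_{a\in\Omega'}a$. It is a factor, because each $R(a,a)$ is a factor and no $R(a,b)$ vanishes. Its commutant $\widetilde{N}$ is a factor which acts on each $a\in\Omega'$, with $N_{i}\subset\widetilde{N}\subset\End(a_{N})$. By the bicommutant theorem, $R(a,b)$ is the space of $\widetilde{N}$-linear maps from $a$ to $b$. By (F2), we obtain a site $k$, a simple object $m\in\CC_{ik}$ and objects $a'\in I_{k}$ such that $a=ma'$ and $V^{a}_{b}\cong\ov{a'}b'$ for $a,b\in\Omega'$.

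Fix $a\in\Omega'\cap\{b_{1},\dots,b_{h}\}$. Each subspace $V^{a}_{y}\subset\ov{a'}\,\ov{m}y$ is invariant under $R(a,a)$, which is the algebra of right $\widetilde{N}$-linear operators on $\ov{a'}$. By (F3), $V^{a}=\ov{a'}W$ for an equivariant field $W$ over $\ov{m}$. This field is admissible and vanishes on $\Omega\setminus\Omega'$. For $b\in\Omega'$, the isomorphism $\ov{a'}W_{b}\cong\ov{a'}b'$ is $R(a,a)$-linear, so $W_{b}\cong b'$. This proves (1). Finally, $\widehat{\Phi}(W)=\widehat{\Phi}(V^{a})=\lambda_{0}$ gives (2), and $\widehat{c}(W)=\widehat{c}(V^{a})$ gives (3).
\end{proof}

Step 3 is a version with several objects of the known fact that an intermediate algebra of an irreducible subfactor of finite index is self-adjoint; compare the criterion for biprojections in \cite{Liu}.

\begin{cor}\label{cor:bound}
With $W$ as above, $T(W)\subset\Xi(W)$ is almost equal to $p^{-1}(A')$ for a cut $A'\subset I_{k}$. Every quantum cut $V$ satisfies $\widehat{c}(V)\geqslant\kappa$.
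\end{cor}

\begin{proof}
Let $A'$ be the set of classes $b'$ of the simple objects $W_{b}$ with $b\in\Omega'$. It is infinite because $mb'\cong b$. Since $\Mor(b',\ov{m}a)\cong\Mor(b,a)$, the fibre $p^{-1}(b')$ consists only of the projection onto $W_{b}$. Thus $T(W)$ is the union of $p^{-1}(A')$ and a subset of the finite set $q^{-1}(B)$. It is disjoint from the infinite set $q^{-1}(A^{c})$, so $A'$ has infinite complement. Moreover $c(T(W))<\infty$ by \eqref{eq:rank}, so $A'$ is a cut. Lemma \ref{lem:coarea} and \eqref{eq:rank} now give $\kappa\leqslant c(T(W))\leqslant\widehat{c}(W)$. Taking $\Phi=c$ proves the last statement.
\end{proof}

\subsection{Nested cuts}

For a cut $A\subset I_{i}$ and a simple object $g\in\CC_{ii}$, the four sets $p^{-1}(A^{\e})\cap q^{-1}(A^{\delta})$ in $\Xi_{g}$ are called the \emph{corners} of $g$. The cut is \emph{nested} if every $g$ has an empty corner.

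\begin{thm}\label{thm:nested}
If some site has a cut, then some site has a nested cut.
\end{thm}

\begin{proof}
By Proposition \ref{prop:narrow}, we can choose a marked narrow cut $(A,a)$, at a site $i$, whose profile is minimal for $\prec$. We first prove that every simple $g\in\CC_{ii}$ has a finite corner.

Assume that the four corners of $g$ are infinite. Define equivariant fields over $g$ as follows. Let $P^{\e}_{y}$ be the sum of the isotypic components of $gy$ with type in $A^{\e}$. Let $Q^{\delta}_{y}$ be $gy$ if $y\in A^{\delta}$ and $0$ otherwise. The projections onto $P^{\e}_{yX}$ and $Q^{\delta}_{y}X$ are central, so \eqref{eq:rank} is an equality and $\widehat{c}(P^{\e})=\widehat{c}(Q^{\delta})=\kappa$. By \eqref{eq:submodular}, the fields $V^{\e\delta}=P^{\e}\wedge Q^{\delta}$ satisfy
\[
\widehat{c}(V^{\e\delta})+\widehat{c}(V^{-\e,-\delta})\leqslant2\kappa.
\]
Each of them is thus flat outside a finite set, and it has infinite support. So $V^{\e\delta}$ is a quantum cut with respect to $A^{\delta}$ and a large enough finite set. Corollary \ref{cor:bound} gives $\widehat{c}(V^{\e\delta})=\kappa$ for all $\e$ and $\delta$.

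Fix $B\subset A$ such that $V^{++}$ and $V^{-+}$ are both admissible, and set
\[
s(V)=\frac1h\sum_{l=1}^{h}\frac{d(V_{b_{l}})}{d(b_{l})},\qquad f(V)=\frac{d(V_{a})}{d(a)},\qquad s_{0}=\min_{l}\frac{1}{h\,d(b_{l})^{2}},\qquad \ell=(1+s_{0})s-f.
\]
The functions $\widehat{s}$ and $\widehat{f}$ take values in $[0,1]$. For each of them, the values at $V^{++}$ and $V^{-+}$ add up to $1$, and the two values of $\widehat{s}$ are positive. One of these two fields, say $V$, therefore satisfies $\widehat{s}(V)\leqslant\widehat{f}(V)$ and $\widehat{s}(V)<1$. It follows that $\widehat{\ell}(V)<s_{0}$.

Apply Proposition \ref{prop:key} to $\Phi=c+\tau\ell$ with $\tau>0$. The resulting field $W$ satisfies
\[
\widehat{c}(W)+\tau\widehat{\ell}(W)\leqslant\kappa+\tau\widehat{\ell}(V).
\]
Thus $\kappa\leqslant\widehat{c}(W)\leqslant\kappa+2\tau$. By point (3) of the proposition, $\widehat{c}(W)=\kappa$ for $\tau$ small enough, and then $\widehat{\ell}(W)<s_{0}$. Some $b_{l}$ lies in $\Omega'$, which gives $\widehat{s}(W)\geqslant1/(h\,d(m)^{2})\geqslant s_{0}$. The inequality $\widehat{\ell}(W)<s_{0}$ therefore forces
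\[
W_{a}\neq0\qquad\text{and}\qquad\widehat{s}(W)<1.
\]

Let $T=T(W)$, which is contained in $q^{-1}(A)$. Since $W_{a}\neq0$, there is $\xi\in T$ with $q(\xi)=a$. Lifting an edge from $a$ to $A^{c}$ shows that $\xi$ has a neighbour outside $T$. By Corollary \ref{cor:bound} we can apply Lemma \ref{lem:coarea} to $T$ and $p$, and we get
\[
\kappa\leqslant\sum_{l}\theta_{l}c(A_{l})\leqslant c(T)\leqslant\widehat{c}(W)=\kappa.
\]
So $(A_{l},p(\xi))$ is a marked narrow cut for some $l$, and $p^{-1}(A_{l})$ is almost equal to $T$. Since $\widehat{s}(W)<1$, either $\Omega'\neq\Omega$ or $d(m)>1$. In both cases $W_{b}\neq\ov{m}b$ for infinitely many $b\in A$, so $q^{-1}(A)\setminus T$ is infinite. Lemma \ref{lem:profile} gives $\rho_{A_{l},p(\xi)}\prec\rho_{A,a}$, a contradiction.

Every $g$ thus has a finite corner, and this remains true for all cuts almost equal to $A$. By Proposition \ref{prop:narrow}, we may replace $A$ by such a cut for which the sequence $\mathbf{c}(A)=(c_{n}(A))_{n}$ is lexicographically minimal. Let $K=p^{-1}(A^{\e})$ and $L=q^{-1}(A^{\delta})$ have finite intersection in $\Xi_{g}$. Then $K\setminus L$ is almost equal to $K$, and $L\setminus K$ is almost equal to $L$. By Lemma \ref{lem:coarea}, both $\mathbf{c}(K\setminus L)$ and $\mathbf{c}(L\setminus K)$ are lexicographically at least $\mathbf{c}(A)$. On the other hand, counting edges gives
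\[
c_{n}(K\setminus L)+c_{n}(L\setminus K)=2c_{n}(A)-2w_{X^{n}}(K\cap L,K^{c}\cap L^{c}).
\]
The last term must therefore vanish for all $n$. By Lemma \ref{lem:covering}(2), one of the corners $K\cap L$ and $K^{c}\cap L^{c}$ is empty.
\end{proof}

\section{The splitting theorem}\label{sec:splitting}

\subsection{The order defined by a nested cut}

Let $A\subset I_{i}$ be a nested cut and let $\DD=\CC_{ii}$. For a group, the translates of $A^{+}$ and $A^{-}$ would be the oriented edges of a tree \cite{Du}. Here only their relative positions make sense, and we record them in the sets
\[
P_{\e\delta}=\{g\in\Irr(\DD)\mid gA^{\delta}\subset A^{\e}\},\qquad E_{\e\delta}=P_{\e\delta}\cap P_{-\e,-\delta},\qquad S_{\e\delta}=P_{\e\delta}\setminus E_{\e\delta}.
\]
They correspond to inclusion, equality and strict inclusion of $q^{-1}(A^{\delta})$ in $p^{-1}(A^{\e})$. Let $M_{\e\delta}$ be the set of elements of $S_{\e\delta}$ which lie neither in $S_{\e+}S_{+\delta}$ nor in $S_{\e-}S_{-\delta}$. These sets obey the following rules.

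\begin{enumerate}[(a)]
\item We have $P_{\e\delta}P_{\delta\eta}\subset P_{\e\eta}$ and $\ov{P_{\e\delta}}=P_{-\delta,-\e}$. The sets $E$, $S$ and $M$ behave in the same way under conjugation.
\item The four sets $P_{\e\delta}$ cover $\Irr(\DD)$, and $P_{\e\delta}$ is disjoint from $P_{-\e,\delta}$ and from $P_{\e,-\delta}$.
\item The sets $S_{\e\delta}P_{\delta\eta}$ and $P_{\e\delta}S_{\delta\eta}$ are contained in $S_{\e\eta}$.
\item The sets $E_{\e\delta}M_{\delta\eta}$ and $M_{\e\delta}E_{\delta\eta}$ are contained in $M_{\e\eta}$.
\end{enumerate}

Rules (a) and (b) follow from Frobenius reciprocity and from the fact that $A$ is nested. For (c), let $g\in P_{\e\delta}$ and $h\in P_{\delta\eta}$, and assume that some $k\subset gh$ lies in $E_{\e\eta}$. Then $\ov{g}\subset h\ov{k}$ lies in $P_{\delta\e}$, so $g\in E_{\e\delta}$. For (d), let $f\in E_{\e\delta}$, $g\in M_{\delta\eta}$ and $k\subset fg$. If $k$ were in $S_{\e\zeta}S_{\zeta\eta}$, then $g\subset\ov{f}k$ would be in $S_{\delta\zeta}S_{\zeta\eta}$ by (c). The other inclusions follow by conjugation.

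\begin{lem}\label{lem:generation}
The sets $E_{\e\delta}$ are finite. Together with the sets $M_{\e\delta}$, they generate $\DD$.
\end{lem}

\begin{proof}
If $g\in E_{\e\delta}$, lifting an edge of $\partial A$ along $q$ and projecting it along $p$ gives an edge of $\partial A$. Thus $g\subset y\ov{a}$ for two endpoints $a$ and $y$ of edges of $\partial A$, which leaves finitely many possibilities.

Let now $g\in S_{\e\delta}$, and assume that $g\subset g_{1}\cdots g_{n}$ with $g_{t}\in S_{\e_{t-1}\e_{t}}$, $\e_{0}=\e$ and $\e_{n}=\delta$. It is enough to bound $n$ in terms of $g$, since for maximal $n$ each $g_{t}$ lies in $M_{\e_{t-1}\e_{t}}$. Fix $a\in A^{\delta}$, a simple object $y\subset ga$ and an integer $L$ such that $y$ is within distance $L$ of $A^{-\e}$. There are vertices $y=y_{0},y_{1},\dots,y_{n}=a$ with $y_{t-1}\subset g_{t}y_{t}$, and $y_{t}\in A^{\e_{t}}$. By Lemma \ref{lem:profile}, the profiles $\rho_{t}=\rho_{A^{\e_{t}},y_{t}}$ are decreasing and distinct, so the pairs $(\e_{t},y_{t})$ are distinct. Moreover $\rho_{t}(X^{L})\leqslant\rho_{0}(X^{L})<d(X)^{L}$, so $y_{t}$ is within distance $L$ of $A^{-\e_{t}}$. All the $y_{t}$ thus lie in the $L$-neighbourhood of $\partial A$, which is finite.
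\end{proof}

\begin{lem}\label{lem:vertex}
The sets $H_{\e\delta}=E_{\e\delta}\cup M_{\e,-\delta}$ satisfy \eqref{eq:context} with $\FF=E_{++}$.
\end{lem}

\begin{proof}
By (a) and (d), we only have to show that $k\in H_{\e\eta}$ when $k\subset gh$ with $g\in M_{\e,-\delta}$ and $h\in M_{\delta,-\eta}$. Note that $\ov{g}\in M_{\delta,-\e}$ and $\ov{h}\in M_{\eta,-\delta}$. We go through the cases given by (b).
\begin{itemize}
\item If $k\in P_{\e\eta}$, then $g\subset k\ov{h}$ and the definition of $M$ force $k\in E_{\e\eta}$.
\item If $k\in P_{-\e,-\eta}$, then $h\subset\ov{g}k$ forces $k\in E_{\e\eta}$ in the same way.
\item If $k\in P_{-\e,\eta}$, then $g\subset k\ov{h}$ lies in $P_{-\e,-\delta}$, which contradicts (b).
\end{itemize}
There remains the case $k\in S_{\e,-\eta}$. Assume that $k\subset uv$ with $u\in S_{\e\zeta}$ and $v\in S_{\zeta,-\eta}$. Then $\Mor(gh,uv)\neq0$, so $\ov{g}u$ and $h\ov{v}$ have a common simple summand $x$.
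\begin{itemize}
\item If $x\in P_{-\delta,-\zeta}$, then $u\subset gx$ lies in $P_{\e,-\zeta}$, which contradicts (b).
\item If $x\in P_{-\delta,\zeta}$, then $\ov{v}\subset\ov{h}x$ lies in $P_{\eta\zeta}$, which contradicts $\ov{v}\in P_{\eta,-\zeta}$.
\item If $x\in P_{\delta\zeta}$, then $h\subset xv$ forces $x\in E_{\delta\zeta}$, and we are back in the first case.
\item If $x\in P_{\delta,-\zeta}$, then $\ov{g}\subset x\ov{u}$ forces $x\in E_{\delta,-\zeta}$, and we are back in the second case.
\end{itemize}
No such $u$ and $v$ exist, so $k\in M_{\e,-\eta}$.
\end{proof}

\subsection{Ends and splittings}

We can now prove our main result.

\begin{thm}\label{thm:main}
For a finitely generated tensor category $\CC$, the following are equivalent:
\begin{enumerate}
\item $\CC$ is Morita equivalent to a tensor category whose fusion graph has more than one end;
\item $\CC$ is Morita equivalent to a non-trivial amalgamated free product or to an HNN extension over a fusion category.
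\end{enumerate}
\end{thm}

\begin{proof}
Assume (1). By Lemma \ref{lem:ends} and Theorem \ref{thm:nested}, there is a nested cut $A\subset I_{i}$. We keep the notation above and show that $\DD=\CC_{ii}$ splits over the fusion category $\FF=E_{++}$.

Suppose first that $E_{+-}=\emptyset$. The family $H$ of Lemma \ref{lem:vertex} generates $\DD$ by Lemma \ref{lem:generation}. Its reduced words are the products $g_{1}\cdots g_{n}$ with $g_{t}\in M_{\e_{t-1}\e_{t}}$. By (c) their summands lie in $S_{\e_{0}\e_{n}}$, which does not contain $\one$. So $H$ is a splitting. If it were trivial, then up to exchanging the signs we would have $\Irr(\DD)=H_{++}=\FF\cup M_{+-}$. For $a,a'\in A^{-}$, no summand of $a'\ov{a}$ lies in $P_{+-}$. This would give $A^{-}\subset\FF a$, whereas $A^{-}$ is infinite.

Suppose now that $E_{+-}=E_{-+}$ is not empty. Consider the tensor subcategories $\FF\cup M_{+-}$ and $\FF\cup E_{+-}$. By (d), multiplying an element of $M_{\e\delta}$ on the appropriate sides by an element of $E_{+-}$ brings it into $M_{+-}$. The two subcategories therefore generate $\DD$. Since $\DD$ is infinite, $M_{+-}\neq\emptyset$. A product alternating between $M_{+-}$ and $E_{-+}$ is either a single element of $E_{-+}$, or has all its summands in some $S_{\e\delta}$ by (c). It never contains $\one$, so $\DD$ is a non-trivial amalgamated free product over $\FF$.

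Conversely, let $H$ be a non-trivial splitting of some $\DD=\CC_{ii}$ over a fusion category $\FF$. We compute the fusion graph using $\FF$ and finitely many letters as generators. Let $D^{\e}$ be the set of simple summands of the reduced words starting from $\e$. If $u$ starts from $+$ and $u'$ from $-$, then $\ov{u}u'$ is reduced. Thus $D^{+}$ and $D^{-}$ are disjoint, and neither contains $\one$.

The product of a letter with an element of $\FF$ is a sum of letters of the same type. If $u$ is a reduced word and $x$ is a letter, then either $ux$ is reduced, or \eqref{eq:context} lets us replace its last two factors by a sum of letters and of elements of $\FF$. It follows that all the neighbours of $D^{\e}$ lie in $D^{\e}\cup\FF$. So finitely many edges leave $D^{+}$.

Since the splitting is non-trivial, there is a reduced word $u$ from $+$ to $+$. Left multiplication by $u$ sends $D^{+}\cup\{\one\}$ into $D^{+}$, so
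\[
d(u)\sum_{a\in D^{+}\cup\{\one\}}d(a)^{2}\leqslant\sum_{y\in D^{+}}\sum_{a\in\Irr(\DD)}d(a)d(y)\dim\Mor(y,ua)=d(u)\sum_{y\in D^{+}}d(y)^{2}.
\]
Hence $D^{+}$ is infinite. The same argument with $\ov{u}$ applies to $D^{-}$, so the fusion graph of $\DD$ has more than one end.
\end{proof}

The principal graph of a subfactor is quasi-isometric to the fusion graph of its even part, which yields the following statement.

\begin{cor}
If the principal graph of a finite index subfactor has more than one end, then its even part is Morita equivalent to a tensor category with a non-trivial splitting over a fusion category.
\end{cor}

\begin{ex}
The number of ends of the fusion graph is not a Morita invariant. The fusion graph of $\Rep(O(2))$ has one end, so by the last part of the proof this category has no non-trivial splitting over a fusion category. It is however Morita equivalent to the category of Hilbert spaces graded by $\mathbb{Z}\rtimes\mathbb{Z}_{2}=\mathbb{Z}_{2}\ast\mathbb{Z}_{2}$.
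\end{ex}

\section{Applications to discrete quantum groups}\label{sec:applications}

In this section $\widehat{\G}$ is a finitely generated discrete quantum group, $\CC=\Rep(\G)$ and $\OO=\OO(\G)$. We regard $\C$ as a left $\OO$-module through the counit.

\subsection{The cohomological criterion}

For quantum groups, the conditions of Theorem \ref{thm:main} can be tested without knowing the Morita class.

\begin{thm}\label{thm:cohomology}
We have $\Ext^{1}_{\OO}(\C,\OO)\neq0$ if and only if $\Rep(\G)$ is Morita equivalent to a tensor category with a non-trivial splitting over a fusion category.
\end{thm}

\begin{proof}
By Theorem \ref{thm:main} and Lemma \ref{lem:ends}, the second condition means that some site has a cut.

Let $K_{a}$ be the Hilbert space of the representation $a$. The dual space $\OO^{*}=\prod_{a}B(K_{a})$, with the action $(xf)(x')=f(x'x)$, is an injective left module. By the orthogonality relations, the finitely supported families form a free submodule of rank one, generated by the Haar state. The long exact sequence then identifies $\Ext^{1}_{\OO}(\C,\OO)$ with the space of families $f$ such that $f_{aX}=f_{a}\otimes1$ for all but finitely many $a$, modulo the families equal to a fixed scalar outside a finite set.

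If the fusion graph is finite, both conditions fail. If it has a cut, both hold, as the indicator function of the cut shows. We may therefore assume that it has exactly one end, so that every cofinite set of vertices contains a connected cofinite set $\Omega$. For such a set, consider the system
\begin{equation}\label{eq:system}
(f_{a}\otimes1)\phi=\phi f_{b}\qquad\text{for all } a,b\in\Omega \text{ and } \phi\in\Mor(b,aX).
\end{equation}
A solution is determined by any one of its components. Thus $\Ext^{1}_{\OO}(\C,\OO)\neq0$ if and only if, for some $\Omega$, there is a non-scalar solution with $f_{a}\in B(K_{a})$.

The system also makes sense for $f_{a}\in\End(a_{N})$. The spaces $B(K_{a})$ and $\End(a_{N})$ are the images of $a\ov{a}$ under two faithful exact functors on $\CC$, the fibre functor and the functor of bounded vectors. In both cases, the two sides of \eqref{eq:system} are induced by the same morphisms $a\ov{a}\to aX\ov{b}$ and $b\ov{b}\to aX\ov{b}$ of $\CC$. For fixed $a$, the finite connected subsets of $\Omega$ containing $a$ therefore define a decreasing net of subobjects of $a\ov{a}$. It stabilizes at an object containing $\one$, whose images under the two functors are the two solution spaces. Consequently, the first system has a non-scalar solution if and only if the solution space $\widetilde{N}$ of the second one is larger than $N$. The space $\widetilde{N}$ is a von Neumann algebra, since the Frobenius transforms of the equations for $(b,a)$ are the equations for $(a,b)$ and the adjoint family.

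Assume that $\widetilde{N}\neq N$. By (F2) we get a site $k$, a simple object $m$ with $d(m)>1$, and objects $a'\in I_{k}$ with $a=ma'$ for $a\in\Omega$. Let $A=\{a'\mid a\in\Omega\}$, which is infinite. If all the neighbours of $a$ lie in $\Omega$, then by \eqref{eq:system} all the neighbours of $a'$ lie in $A$. So $c(A)<\infty$. If $A$ were cofinite, all the summands of $\ov{m}a$ would lie in $A$ for some $a\in\Omega$. Since $\Mor(b',\ov{m}a)\cong\Mor(b,a)$, we would get $\ov{m}a\cong a'$ and $d(m)=1$. Hence $A$ is a cut.

Conversely, let $A\subset I_{k}$ be a cut and let $y\in I_{k}$. For $b\in\Irr(\CC)$, let $e_{b}$ be the projection of $yb$ onto its isotypic components with type in $A$. For suitable $\Omega$, no summand of $yb$ with $b\in\Omega$ is an endpoint of $\partial A$. The $e_{b}$ then satisfy \eqref{eq:system} with $1_{y}\otimes\phi$ in place of $\phi$. Their matrix coefficients with respect to bounded vectors of $y$ thus belong to $\widetilde{N}$. If $\widetilde{N}=N$, it follows that $e_{b}=e\otimes1_{b}$ for a fixed $e\in\End(y_{N})$. This operator commutes with $N_{k}$, so it is $0$ or $1$. Then $A$ is finite or cofinite, which is impossible.
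\end{proof}

\subsection{The torsion-free case}

Recall that $\widehat{\G}$ is \emph{torsion-free} if every ergodic action of $\G$ on a finite-dimensional C*-algebra is the adjoint action of an irreducible representation \cite{Me}. Equivalently, every connected Q-system in $\CC$ has the form $\ov{v}v$ with $v\in\CC$; see \cite{AD}. In that case $\CC_{ii}\simeq\CC$ for every site $i$. Moreover, $\CC$ has no non-trivial fusion subcategory, because the Hopf algebra of such a subcategory would be a matrix algebra with a character. We therefore look more closely at splittings over the trivial category.

\begin{lem}\label{lem:normalform}
Let $H$ be a splitting of a finitely generated tensor category $\DD$ over $\{\one\}$. The reduced words are simple and pairwise non-isomorphic, and they exhaust $\Irr(\DD)\setminus\{\one\}$. The categories $H_{++}$ and $H_{--}$ are finitely generated. If $H_{+-}\neq\emptyset$, then $\DD$ is generated by an object whose summands lie in $H_{+-}$.
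\end{lem}

\begin{proof}
Let $u$ and $u'$ be reduced words. If they start from different signs, then $\ov{u}u'$ is reduced. Otherwise, let $g_{1}$ and $g_{1}'$ be their first letters. Then $\ov{g}_{1}g_{1}'$ is a sum of letters, together with one copy of $\one$ when $g_{1}$ and $g_{1}'$ are the same letter of the same type. By induction on the length, $\dim\Mor(u,u')$ is $1$ if the words coincide and $0$ otherwise. We saw in the proof of Theorem \ref{thm:main} that every non-trivial simple object occurs in a reduced word.

Choose finitely many letters generating $\DD$. The smallest family containing them and satisfying \eqref{eq:context} is again a splitting, so it equals $H$ by uniqueness of reduced words. This concludes the proof if $H_{+-}=\emptyset$. Otherwise, fix $t\in H_{+-}$. Let $v$ be the sum of $t$ and, for each chosen letter $x$, of $xt$, $tx$, $x$ or $\ov{x}$ according as $x$ lies in $H_{++}$, $H_{--}$, $H_{+-}$ or $H_{-+}$. Then $v$ generates $\DD$, while $v\ov{v}$ and $\ov{v}v$ generate $H_{++}$ and $H_{--}$.
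\end{proof}

\begin{thm}\label{thm:torsionfree}
Let $\widehat{\G}$ be finitely generated and torsion-free. Then $\Ext^{1}_{\OO}(\C,\OO)\neq0$ if and only if $\G$ is a free product of two non-trivial compact quantum groups or a free complexification.
\end{thm}

\begin{proof}
Both constructions give non-trivial splittings, by Example \ref{ex:complexification} for the second one, so Theorem \ref{thm:cohomology} applies. Conversely, if the cohomology does not vanish, then $\CC$ itself has a non-trivial splitting $H$ over $\{\one\}$. If $H_{+-}=\emptyset$, it is a free product.

Otherwise, let $v$ be the generator given by Lemma \ref{lem:normalform} and let $\widetilde{\G}$ be the free complexification of $(\G,v)$. Sending $z$ to $1$ defines a surjective morphism $\OO(\widetilde{\G})\to\OO(\G)$. It maps the reduced words of Example \ref{ex:complexification} to reduced words of $H$. By Lemma \ref{lem:normalform}, it thus sends non-trivial irreducible representations to non-trivial irreducible representations. It therefore preserves the Haar states, which are faithful, and it is an isomorphism.
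\end{proof}

\subsection{Cohomological dimension one}

The \emph{cohomological dimension} of $\widehat{\G}$ is the projective dimension of the $\OO$-module $\C$. It does not increase when passing to quantum subgroups \cite{Bi16,Ch}, and it equals $3$ for $\widehat{U}_{N}^{+}$ with $N\geqslant2$ \cite{Bi18}.

To iterate our splittings we need two invariants. One is the first $L^{2}$-Betti number $\beta$ of a tensor category. By \cite{PSV}, it is a Morita invariant and $\beta(\DD_{1}\ast\DD_{2})=\beta(\DD_{1})+\beta(\DD_{2})+1$ when both factors are infinite. It is finite for finitely generated categories \cite{KRVV}. The other is the dimension $\gamma$ of the space of \emph{gradings}, that is, of real functions $\chi$ on simple objects such that $\chi(k)=\chi(g)+\chi(h)$ whenever $k\subset gh$. It is also finite for finitely generated categories.

\begin{lem}\label{lem:gradings}
The number $\gamma$ is a Morita invariant. If $H$ is a splitting of $\DD$ over $\{\one\}$, then $\gamma(H_{\e\e})\leqslant\gamma(\DD)$, and $\gamma(H_{\e\e})+1\leqslant\gamma(\DD)$ if $H_{+-}\neq\emptyset$.
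\end{lem}

\begin{proof}
Consider four non-empty sets $H_{\e\delta}$ satisfying \eqref{eq:context}. They may come from a splitting, or be the sets of simple objects attached to two sites. Fix $t_{+}=\one$ and $t_{-}=t\in H_{+-}$, and let $\chi$ be a grading of $H_{++}$. If $k\subset t\ov{t}$, then $t\subset k^{n}t$ for all $n$, so the finitely many summands of $t\ov{t}$ realize all the degrees $n\chi(k)$. Hence $\chi$ vanishes on $t\ov{t}$. For $g\in H_{\e\delta}$, it follows that $\chi$ is constant on the summands of $t_{\e}g\ov{t}_{\delta}$. Assigning this value to $g$ extends $\chi$ additively to the four sets.

We can also add a constant on $H_{+-}$ and subtract it on $H_{-+}$, and an extension is determined by its value at $t$. The gradings of the family thus form a space of dimension $\gamma(H_{++})+1$, which equals $\gamma(H_{--})+1$ by symmetry. This proves Morita invariance. For a splitting of either type, a grading of the family extends to $\DD$ by summing over the letters of reduced words, which gives the inequalities.
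\end{proof}

\begin{thm}\label{thm:cd}
A finitely generated torsion-free discrete quantum group has cohomological dimension at most one if and only if it is a free group.
\end{thm}

\begin{proof}
Free groups have cohomological dimension at most one. For the converse, call a tensor category \emph{free} if its simple objects are invertible and form a free group. If $t$ is simple and $t\ov{t}$ lies in a free category, the summands of $t\ov{t}$ are the $g$ with $gt\cong t$. They form a finite subgroup, which is trivial, so $t$ is invertible. In particular, freeness is a Morita invariant.

We prove that every finitely generated tensor subcategory $\DD\subset\CC$ is free, by induction on the pair $(\gamma(\DD),\lfloor\beta(\DD)\rfloor)$ in the lexicographic order. If $\DD$ is finite, it is trivial. Otherwise, let $\OO'$ be its Hopf algebra, whose augmentation ideal $J$ is finitely generated and projective. If $\Ext^{1}_{\OO'}(\C,\OO')$ vanished, so would $\Ext^{1}_{\OO'}(\C,J)$. The counit would then split, and $\OO'$ would contain a non-zero integral and be finite-dimensional. By Theorem \ref{thm:cohomology}, some $\DD_{ii}$ therefore splits non-trivially over a fusion category.

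We have $\DD_{ii}\subset\CC_{ii}\simeq\CC$. The splitting $H$ is thus over $\{\one\}$, and $H_{++}$ and $H_{--}$ are equivalent to finitely generated subcategories of $\CC$ by Lemma \ref{lem:normalform}. If $H_{+-}=\emptyset$, both are infinite, so $\gamma(H_{\e\e})\leqslant\gamma(\DD)$ and $\beta(H_{\e\e})\leqslant\beta(\DD)-1$. By induction they are free, and so is their free product $\DD_{ii}$. If $H_{+-}\neq\emptyset$, then $\gamma(H_{++})<\gamma(\DD)$, so $H_{++}$ is free. Any $t\in H_{+-}$ is then invertible, and $\Irr(\DD_{ii})$ is the free group $H_{++}\ast\langle t\rangle$. In both cases $\DD$ is free.

Taking $\DD=\CC$, we see that all irreducible representations of $\G$ are one-dimensional and that $\OO$ is the algebra of a free group.
\end{proof}

\begin{rem}
Without torsion-freeness, the argument on the augmentation ideal still shows that an infinite finitely generated discrete quantum group of cohomological dimension one splits, up to Morita equivalence, over a fusion category. We have not proved that successive splittings terminate in that case. A quantum version of Dunwoody's accessibility results would be the next step towards his description \cite{Du} of all groups of cohomological dimension one over $\C$.
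\end{rem}

\end{document}
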